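\documentclass[11pt]{article}

\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{enumitem}
\usepackage{times}
\usepackage{mdframed}
\usepackage{hyperref}

\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\supp}{supp}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LP}{\mathrm{LP}}
\newcommand{\OPT}{\mathrm{OPT}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\title{Approximation Schemes for Integer Programs\\ with Bounded Subdeterminants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A central conjecture in integer programming states that programs with subdeterminants bounded by a constant $\Delta$ can be solved in polynomial time. It is known for $\Delta\leq 2$. For larger $\Delta$, the known efficient algorithms need additional structure, such as two nonzero entries per row or a close relation to a totally unimodular matrix.

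We prove approximate versions of the conjecture for every $\Delta$. First, for an arbitrary feasible program with bounded subdeterminants and any fixed $\varepsilon>0$, we find in polynomial time an integer point that is at least as good as the optimum and violates only an $\varepsilon$-fraction of the constraints, measured by any given weights. Second, we give a polynomial-time approximation scheme, with no violated constraints, for all packing and covering programs with bounded subdeterminants. We also show that their additive integrality gap is sublinear in the value of the relaxation. Both algorithms rest on one theorem about $\ell_1$-minimization over subspaces with bounded subdeterminants, and neither uses a structure theorem for graphs or matroids. The exact conjecture remains open.
\end{abstract}

\section{Introduction}

Integer programs with a totally unimodular constraint matrix can be solved by linear programming, and this accounts for the tractability of many flow, cut, and matching problems (see~\cite{schrijver}). It is natural to ask how much of this survives when the subdeterminants are bounded by a constant other than one. For $\Delta\in\Z_{>0}$, a matrix $A\in\Z^{m\times n}$ is \emph{$\Delta$-modular} if it has rank $n$ and all its $n\times n$ minors are at most $\Delta$ in absolute value. An integer matrix is \emph{totally $\Delta$-modular} if this bound holds for its minors of all sizes. A conjecture going back to Shevchenko~\cite{shevchenko} predicts that, for every fixed $\Delta$, integer programs with such matrices are solvable in polynomial time.

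Artmann, Weismantel, and Zenklusen~\cite{awz} proved the case $\Delta=2$ by a reduction to totally unimodular problems with a parity constraint. With larger $\Delta$ in mind, N\"agele, Sudakov, and Zenklusen~\cite{nsz} showed how to minimize submodular functions under congruency constraints of constant prime power modulus. This line of work led to randomized feasibility algorithms for matrices whose $n\times n$ minors all lie in $\{0,\pm\Delta\}$, for $\Delta=3$~\cite{nsaz} and $\Delta=4$~\cite{nnsz}.

A second line of work allows any constant $\Delta$ but ties the matrix to a graph. Fiorini, Joret, Weltge, and Yuditsky~\cite{fjwy} solved totally $\Delta$-modular programs with two nonzeros per row or per column. Extensions to matrices with a constant number of additional rows and columns appear in~\cite{aprile,kober}, and the natural formulations of several classical combinatorial problems are treated in~\cite{fiorini26}.

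Asking only for approximate solutions has not removed these restrictions so far. Approximation schemes were obtained for stable sets in graphs with few disjoint odd cycles~\cite{bock,tazari}, which is again a case with two nonzeros per row. For covering programs, rounding up an optimal vertex of the relaxation gives a $\Delta$-approximation. To our knowledge, no approximation scheme was known for general packing or covering programs, for any $\Delta\geq3$.

In this paper we obtain approximation schemes that need no such structure. We start with the problem in its full generality.

\begin{mdframed}[leftmargin=1cm,rightmargin=1cm]
{\bf $\Delta$-Modular Integer Programming:}
Given a $\Delta$-modular matrix $A\in\Z^{m\times n}$ and vectors $b\in\Z^m$ and $c\in\Q^n$, solve
\begin{equation}\label{eq:IP}\tag{IP}
\min\{c^\top x \mid Ax\leq b,\; x\in\Z^n\}\enspace.
\end{equation}
\end{mdframed}
We assume throughout that the linear relaxation of~\eqref{eq:IP} is not unbounded. Congruency constraints fit into this model: if the product of their moduli is $M$, they restrict $x$ to a coset of a sublattice of index at most $M$, and a change of variables gives a $\Delta M$-modular program.

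Deciding feasibility of~\eqref{eq:IP} in polynomial time is itself open, so for this problem we will relax the constraints and keep the objective exact. For the following two problems, feasibility is trivial and we can ask for an approximation in the usual sense.

\begin{mdframed}[leftmargin=1cm,rightmargin=1cm]
{\bf Totally $\Delta$-Modular Packing and Covering:}
Given a totally $\Delta$-modular matrix $A\in\Z_{\geq0}^{m\times n}$ and vectors $b\in\Z^m$, $u\in\Z^n_{\geq0}$, and $c\in\Q^n_{\geq0}$, solve
\begin{align}
&\max\{c^\top x \mid Ax\leq b,\; 0\leq x\leq u,\; x\in\Z^n\}\enspace,\quad\text{or}\label{eq:PACK}\tag{PACK}\\
&\min\{c^\top x \mid Ax\geq b,\; 0\leq x\leq u,\; x\in\Z^n\}\enspace.\label{eq:COVER}\tag{COVER}
\end{align}
\end{mdframed}
These include all instances of weighted set packing, set cover, and multicover with bounded subdeterminants. Rows and columns may be dense.

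We write $[k]\coloneqq\{1,\ldots,k\}$ and $w(S)\coloneqq\sum_{i\in S}w_i$. Row $r$ of $A$ is $a_r^\top$, and $A_T$ consists of the rows indexed by $T$. The $i$-th unit vector is $e_i$.

\subsection{Our results}

All algorithms in this paper are deterministic. Our first result applies to every instance of~\eqref{eq:IP}.

\begin{theorem}\label{thm:general}
Fix $\Delta\in\Z_{>0}$ and $\varepsilon\in(0,1)$. There is a polynomial-time algorithm that, given an instance of~\eqref{eq:IP} and weights $w\in\Q^m_{\geq0}$, either correctly reports infeasibility or returns $x\in\Z^n$ such that
\begin{enumerate}[label=(\roman*),itemsep=-0.2em,topsep=0.2em]
\item $c^\top x\leq c^\top x^*$ for every feasible solution $x^*$ of~\eqref{eq:IP},
\item the constraints violated by $x$ have total weight at most $\varepsilon\cdot w([m])$, and
\item no constraint is violated by more than a constant depending only on $\Delta$ and $\varepsilon$.
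\end{enumerate}
\end{theorem}

With unit weights and $\varepsilon<1/m$, such a point is an optimal solution. Thus only the dependence of the running time on $\varepsilon$ separates Theorem~\ref{thm:general} from the conjecture. For packing and covering, we can satisfy every constraint and lose a little in the objective instead.

\begin{theorem}\label{thm:ptas}
For every fixed $\Delta$, both~\eqref{eq:PACK} and~\eqref{eq:COVER} admit a polynomial-time approximation scheme. Relative error $\varepsilon$ is reached in time $n^{O((\Delta^4/\varepsilon)^{13})}$ times a polynomial in the input size.
\end{theorem}

In particular, neither problem is APX-hard for any fixed $\Delta$, unless $\mathrm{P}=\mathrm{NP}$. We derive Theorem~\ref{thm:ptas} from a bound on the integrality gap that does not depend on the dimension. Let $c_{\max}$ denote the largest entry of $c$.

\begin{theorem}\label{thm:gap}
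Given $\Delta$ and a feasible instance of~\eqref{eq:PACK} or~\eqref{eq:COVER} whose relaxation has optimal value $\LP$, one can find in polynomial time a feasible solution $x$ with
\begin{equation*}
|c^\top x-\LP| = O\big(\Delta^4\cdot\LP^{12/13}\cdot c_{\max}^{1/13}\big)\enspace.
\end{equation*}
\end{theorem}

Here $\Delta$ need not be constant, and the hidden constant is absolute. For a fixed $\Delta$, the ratio between the integer and fractional optima therefore tends to one as $\LP/c_{\max}$ grows. This is an asymptotic counterpart of the integrality of totally unimodular systems.

\subsection{Overview of main steps of our technique}

It is convenient to work with subspaces. Call $V\subseteq\R^E$ \emph{$\Delta$-modular} if it is $\{0\}$ or the column space of a $\Delta$-modular matrix. We study how much it costs to complete prescribed values on some coordinates to a vector of $V$.

\begin{definition}[Extension cost]
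Let $I$ and $U$ be disjoint finite sets, let $V\subseteq\R^{I\cup U}$ be a subspace, and let $\ell\in\Q^U_{\geq0}$. The extension cost of $p\in\R^I$ is
\begin{equation*}
\cost(p)\coloneqq\min\Big\{\sum_{e\in U}\ell_e|z_e| \;\Big|\; z\in V,\; z_I=p\Big\}\enspace,
\end{equation*}
where the minimum over the empty set is $\infty$.
\end{definition}

This function is symmetric, positively homogeneous, and subadditive. For general subspaces it can equal the $\ell_\infty$-norm, in which case sign vectors cost no more than unit vectors. Our key statement is that bounded subdeterminants exclude this.

\begin{theorem}\label{thm:key}
There is an absolute constant $\kappa\in\Z_{>0}$ with the following property. Let $\Delta,R\in\Z_{>0}$, let $V\subseteq\R^{I\cup U}$ be $\Delta$-modular, and let $\ell\in\Q^U_{\geq0}$. If $|I|\geq t(\Delta,R)\coloneqq\kappa\Delta^{16}R^6$, then one can find in polynomial time a vector $\sigma\in\{-1,1\}^I$ with
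\begin{equation*}
\cost(\sigma)\geq R\cdot\min_{i\in I}\cost(e_i)\enspace.
\end{equation*}
\end{theorem}

The threshold $t(\Delta,R)$ depends neither on $U$ nor on $\ell$. Both algorithms use the theorem as a dichotomy. A cheap unit vector identifies a light part of the matrix whose removal halves the largest subdeterminant, and this can happen at most $\log_2\Delta$ times in a row. An expensive sign vector yields an improving step in a local search. The potential of that search is the classical concave penalty $s(1-s)$ for fractional values~\cite{raghavachari}.

For Theorem~\ref{thm:general}, the local search may also end with a small set of rows of the following kind.

\begin{definition}[Obstruction]
A set $Z$ of linearly independent rows of $A$ is an obstruction if there is $\lambda\in\R^Z\setminus\Z^Z$ with $A_Z^\top\lambda\in\Z^n$.
\end{definition}

An obstruction is a congruency constraint hidden in the matrix: every $x\in\Z^n$ satisfies $\lambda^\top A_Zx\equiv0\pmod 1$. If $Z$ has constant size, we can enumerate the values of $A_Zx$, and fixing them halves $\Delta$.

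\subsection{Organization of the paper}

Section~\ref{sec:general} derives Theorem~\ref{thm:general} from Theorem~\ref{thm:key}, which is proved in Section~\ref{sec:key}. Section~\ref{sec:packing} treats packing and covering programs. Section~\ref{sec:barriers} discusses limits on improving the guarantees.

\section{Reducing Theorem~\ref{thm:general} to extension costs}\label{sec:general}

We begin with some standard linear algebra. A set $B\subseteq E$ is a \emph{coordinate basis} of $V\subseteq\R^E$ if $z\mapsto z_B$ is a bijection from $V$ to $\R^B$. The vectors $z^j\in V$ with $z^j_B=e_j$, for $j\in B$, are its \emph{fundamental vectors}. A sum of vectors is \emph{conformal} if no two terms have opposite signs in any coordinate.

\begin{lemma}\label{lem:basic}
Let $V\subseteq\R^E$ be $\Delta$-modular.
\begin{enumerate}[label=(\roman*),itemsep=-0.2em,topsep=0.2em]
\item\label{it:closed} The subspace $V^\perp$, the coordinate projections of $V$, and the subspaces $\{z\in V\mid z_X=0\}$ for $X\subseteq E$ are $\Delta$-modular.
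\item\label{it:cramer} For every coordinate basis there is $\delta\in[\Delta]$ such that each of its fundamental vectors $z^j$ satisfies $\delta z^j\in\Z^E$ and $\|\delta z^j\|_\infty\leq\Delta$.
\item\label{it:conformal} Every vector of $V$ is a conformal sum of at most $\dim V$ multiples of fundamental vectors, possibly of different coordinate bases. Such a sum can be found in polynomial time.
\item\label{it:support} Let $E=I\cup U$, and let $p\in\Z^I$ have finite extension cost. One can find in polynomial time a vector $z$ attaining $\cost(p)$ such that no nonzero vector of $V$ is supported in $\supp(z_U)$. This vector satisfies $\ell(\supp(z_U))\leq\Delta\cdot\cost(p)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The maximal minors of a basis matrix of a subspace, its Pl\"ucker coordinates, are unique up to a common factor. For a basis of the lattice of integer points in a rational subspace, they are coprime integers. Hence a subspace is $\Delta$-modular exactly if its Pl\"ucker coordinates can be scaled to integers of absolute value at most $\Delta$. Up to signs, $V^\perp$ has the same Pl\"ucker coordinates as $V$. If $\{z\in V\mid z_e=0\}\neq V$, then its nonzero Pl\"ucker coordinates are, up to signs, the nonzero ones of $V$ that use row $e$. Projection is the dual operation, so~\ref{it:closed} follows. Item~\ref{it:cramer} is Cramer's rule. Item~\ref{it:conformal} is the decomposition into vectors of minimal support~\cite{rockafellar}, each of which is a multiple of a fundamental vector.

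For~\ref{it:support}, take any minimizer $z$. If a nonzero $d\in V$ is supported in $\supp(z_U)$, then the objective is linear along $d$ near $z$, and hence constant. We can therefore move along $d$ or $-d$ until another entry vanishes. Once no such $d$ remains, the complement of $\supp(z_U)$ contains a coordinate basis. As $z$ is integral there, \ref{it:cramer} shows that its nonzero entries have absolute value at least $1/\Delta$.
\end{proof}

For the rest of this section, $A\in\Z^{m\times n}$ is $\Delta$-modular, and we assume without loss of generality that $w([m])=1$. Theorem~\ref{thm:general} follows from two lemmas. The first one lets us branch on an obstruction.

\begin{lemma}\label{lem:branch}
Suppose that the relaxation of~\eqref{eq:IP} is feasible, and let $Z$ be an obstruction. Then $\Delta\geq2$, and one can construct at most $(2n\Delta+1)^{|Z|}$ sets of the form $x^0+Q\Z^{n-|Z|}\subseteq\Z^n$, each in polynomial time, such that
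\begin{enumerate}[label=(\roman*),itemsep=-0.2em,topsep=0.2em]
\item $AQ$ is $\lfloor\Delta/2\rfloor$-modular, unless $|Z|=n$ and the sets are single points, and
\item if~\eqref{eq:IP} is feasible, then one of the sets contains an optimal solution.
\end{enumerate}
\end{lemma}

The second one says that, unless we find a small obstruction, any system of equations with integral right-hand side and a fractional solution becomes integrally solvable after a light set of rows is removed.

\begin{lemma}\label{lem:dichotomy}
Let $\theta\in(0,1)$, $x\in\Q^n$, and $T\subseteq[m]$ with $A_Tx$ integral. In time polynomial in the input size, $\Delta$, and $1/\theta$, one can find either
\begin{enumerate}[label=(\roman*),itemsep=-0.2em,topsep=0.2em]
\item an obstruction of size $O(\Delta^{40}\theta^{-6})$, or
\item a set $S\subseteq T$ with $w(S)\leq\theta$ such that $A_{T\setminus S}\,x'=A_{T\setminus S}\,x$ for some $x'\in\Z^n$.
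\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
If the relaxation is infeasible, we report infeasibility. Otherwise, set
\begin{equation*}
\eta\coloneqq\varepsilon/3\enspace,\qquad K\coloneqq\lceil\Delta\eta^{-\Delta^2-1}\rceil\enspace,\qquad\theta\coloneqq\eta/(K+1)\enspace.
\end{equation*}
We describe a rounding procedure that returns either a point as in the theorem or an obstruction of constant size. It maintains a point $x$ and a set $D$ of discarded rows, with the following invariants:
\begin{itemize}[itemsep=-0.2em,topsep=0.2em]
\item the rows in $T\coloneqq\{r\in[m]\mid a_r^\top x\in\Z\}$ have rank $n$,
\item $x$ satisfies all constraints outside $D$, and
\item $c^\top x$ is at most the optimal value of the relaxation.
\end{itemize}
Initially, $x$ is an optimal vertex of the relaxation and $D=\emptyset$. We write $F\coloneqq[m]\setminus(T\cup D)$. Each round has three steps.

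\emph{Step 1: finding directions.} Apply Lemma~\ref{lem:dichotomy}. If it gives an obstruction, return it. Otherwise add $S$ to $D$. Extend a maximal independent set $B_0$ of rows in $T\setminus S$ to a set $B\subseteq T$ of $n$ independent rows, and let $\delta\coloneqq|\det A_B|$. Let $Y$ consist of the columns of $A_B^{-1}$ indexed by $B\setminus B_0$, each signed so that $c^\top y\leq0$. Every $y\in Y$ satisfies
\begin{equation}\label{eq:directions}
A_{T\setminus S}\,y=0\enspace,\qquad \delta Ay\in\Z^m\enspace,\qquad \|\delta Ay\|_\infty\leq\Delta\enspace.
\end{equation}
For the point $x'$ of Lemma~\ref{lem:dichotomy}, the vector $A_B(x'-x)$ is integral and vanishes on $B_0$. So $x'-x$ is an integer combination of $Y$. The group $A_B^{-1}\Z^n/\Z^n$ has order $\delta$, and every element of the subgroup generated by $Y$ is a sum of fewer than $\delta$ members of $Y$, with repetition allowed. A breadth-first search in this group thus finds $y^1,\ldots,y^q\in Y$ with $q<\delta$ and
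\begin{equation*}
\bar x\coloneqq x+y^1+\dots+y^q\in\Z^n\enspace.
\end{equation*}

\emph{Step 2: stopping.} If $w(F)\leq\eta$, return $\bar x$.

\emph{Step 3: pivoting.} Otherwise, note that each row of $F$ is fractional at $x$ and integral at $\bar x$. Hence for some $y\in\{y^1,\ldots,y^q\}$, the set $F_y\coloneqq\{r\in F\mid a_r^\top y\neq0\}$ has weight $\omega\geq\eta/\Delta$. The \emph{breakpoint} of $r\in F_y$ is the least $\alpha>0$ with $a_r^\top(x+\alpha y)\in\Z$. By~\eqref{eq:directions} and $\delta x\in\Z^n$, it is a fraction with numerator in $[\delta-1]$ and denominator in $[\Delta]$. So there are only $L\leq\Delta^2$ different breakpoints $\alpha_1<\dots<\alpha_L$.

Let $W_l$ be the weight of the rows of $F_y$ with breakpoint at most $\alpha_l$, and let $W_0\coloneqq0$. Choose the least $l\in[L]$ with $W_l\geq\eta^{L-l}\omega$, which exists because $W_L=\omega$. Then
\begin{equation}\label{eq:pivot}
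W_l\geq\eta^{\Delta^2+1}/\Delta\qquad\text{and}\qquad W_{l-1}\leq\eta W_l\enspace.
\end{equation}
Add the rows with breakpoint less than $\alpha_l$ to $D$, and replace $x$ by $x+\alpha_ly$.

The invariants are preserved. Indeed, $n-1$ rows of $B$ are orthogonal to $y$, and together with a row of breakpoint $\alpha_l$ they form $n$ independent rows with integral values. Rows of $T\setminus D$ keep their values. Every other row outside $D$ moves at most to an adjacent integer, so it stays satisfied because $b$ is integral. Finally, $c^\top y\leq0$.

No row ever enters $F$, and each pivot removes weight $W_l$ from $F$. By~\eqref{eq:pivot}, there are at most $K$ pivots, and the rows discarded in Step~3 have total weight at most $\eta$. The rows discarded in Step~1 have total weight at most $(K+1)\theta=\eta$. A point $\bar x$ returned in Step~2 violates only rows of $D\cup F$, of weight at most $3\eta=\varepsilon$, and satisfies $c^\top\bar x\leq c^\top x$. By~\eqref{eq:directions}, each pivot and the final step change each row value by at most $\Delta$. So no violation exceeds $(K+1)\Delta$.

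If the procedure returns an obstruction, we apply Lemma~\ref{lem:branch}. For each resulting set, we substitute $x=x^0+Q\xi$ and recurse, with the same $m$ constraints and weights. Single points are checked directly. We output the best point returned by any branch, and report infeasibility if there is none. This is correct by induction on $\Delta$. The recursion has depth at most $\log_2\Delta$ and polynomially many branches at each node.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:branch}}

We first bound the range of $A_Zx$ by the proximity argument of Cook, Gerards, Schrijver, and Tardos~\cite{cgst}. Let $x$ be an optimal solution of the relaxation. If~\eqref{eq:IP} is feasible, choose an optimal solution $x^*$ minimizing $\|A(x^*-x)\|_1$. By Lemma~\ref{lem:basic}\,\ref{it:conformal}, there is a conformal sum $A(x^*-x)=\sum_j\alpha_jAy^j$ with at most $n$ terms, where $\alpha_j>0$ and each $y^j$ is, up to sign, a column of some matrix $\det(A_B)A_B^{-1}$. Thus $y^j\in\Z^n$ and $\|Ay^j\|_\infty\leq\Delta$. If $\alpha_j\geq1$, then both $x+y^j$ and $x^*-y^j$ satisfy all constraints. The first fact gives $c^\top y^j\geq0$, and then $x^*-y^j$ contradicts the choice of $x^*$. Hence $\|A(x^*-x)\|_\infty\leq n\Delta$.

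Now compute a unimodular matrix $(Q'\;Q)$ with $A_Z(Q'\;Q)=(H\;0)$ and $H$ square. For each $v\in\Z^Z$ with $\|v-A_Zx\|_\infty\leq n\Delta$, the set $\{x'\in\Z^n\mid A_Zx'=v\}$ is empty or of the form $x^0+Q\Z^{n-|Z|}$. One of these sets contains $x^*$. As $Z$ is an obstruction, $H^\top\lambda$ is integral for a non-integral $\lambda$, so $|\det H|\geq2$. For any set $X$ of $n-|Z|$ independent rows of $AQ$, we have
\begin{equation*}
|\det H|\cdot|\det(A_XQ)|=|\det A_{Z\cup X}|\leq\Delta\enspace,
\end{equation*}
which proves the remaining claims.\qed

\subsection{Proof of Lemma~\ref{lem:dichotomy}}

For a lattice $\Lambda$ of integer vectors, let $\mu(\Lambda)$ be the largest absolute value of a maximal minor of a basis of $\Lambda$, with $\mu(\{0\})\coloneqq1$. For $S\subseteq T\subseteq[m]$, let $\Lambda_T\coloneqq A_T\Z^n$, and let $\Lambda_T^S$ consist of the vectors of $\Lambda_T$ supported in $S$. This is the kernel of the projection of $\Lambda_T$ onto $\Lambda_{T\setminus S}$. Extending a basis of the kernel gives a block triangular basis of $\Lambda_T$, so
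\begin{equation}\label{eq:mu}
\mu(\Lambda_T^S)\cdot\mu(\Lambda_{T\setminus S})\leq\mu(\Lambda_T)\enspace.
\end{equation}
In particular, $1\leq\mu(\Lambda_T)\leq\Delta$ for all $T$. Set $R\coloneqq\lceil2\Delta^4/\theta\rceil$ and $t\coloneqq t(\Delta,R)=O(\Delta^{40}\theta^{-6})$. Lemma~\ref{lem:dichotomy} follows by applying the next lemma at most $\log_2\Delta$ times, each time removing $S$ from $T$.

\begin{lemma}\label{lem:oneStep}
Suppose that $A_Tx\in\Z^T\setminus\Lambda_T$. Within the time bound of Lemma~\ref{lem:dichotomy}, one can find an obstruction of size less than $2t$, or a set $S\subseteq T$ with $w(S)\leq\theta/\Delta$ and $\mu(\Lambda_{T\setminus S})\leq\mu(\Lambda_T)/2$.
\end{lemma}

\begin{proof}
Let $V_T$ be the column space of $A_T$. Call $\lambda\in\Q^T$ a \emph{witness} if $A_T^\top\lambda\in\Z^n$ and $\lambda^\top A_Tx\notin\Z$. By the integer Farkas lemma, a witness exists and can be found in polynomial time~\cite[Chapters 4 and 5]{schrijver}. Adding an integer vector or a rational vector of $V_T^\perp$ to a witness gives a witness. We perform a local search with the potential
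\begin{equation*}
\Psi(\lambda)\coloneqq\sum_{r\in T}(\lambda_r-\lfloor\lambda_r\rfloor)(\lceil\lambda_r\rceil-\lambda_r)\in[0,m]\enspace.
\end{equation*}

Each iteration starts by normalizing $\lambda$. The function $\Psi$ is concave on the polytope $\{\lambda'\in\lambda+V_T^\perp\mid\lfloor\lambda\rfloor\leq\lambda'\leq\lceil\lambda\rceil\}$, so we can pass to a vertex without increasing $\Psi$. We then subtract integer parts. Now $\lambda\in[0,1)^T$, and $Z\coloneqq\supp(\lambda)$ is a nonempty set of independent rows. So $Z$ is an obstruction. Extending $Z$ to $n$ independent rows of $A$ and using Cramer's rule, we get
\begin{equation}\label{eq:margin}
1/\Delta\leq\lambda_r\leq1-1/\Delta\quad\forall r\in Z\enspace.
\end{equation}

If $|Z|<2t$, we return $Z$. Otherwise, let $I$ consist of the $t$ lightest rows of $Z$, each of which has weight at most $1/t$. Let $U\coloneqq T\setminus Z$ and $\ell\coloneqq w_U$. Consider extension costs in the subspace $\{z\in V_T\mid z_{Z\setminus I}=0\}$, projected onto $I\cup U$. It is $\Delta$-modular by Lemma~\ref{lem:basic}\,\ref{it:closed}.

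\emph{Case 1: $\cost(e_i)\leq\Delta^2/R$ for some $i\in I$.} Let $z\in V_T$ be the extension of $e_i$ given by Lemma~\ref{lem:basic}\,\ref{it:support}, and let $S\coloneqq\supp(z)$. Then $S\cap Z=\{i\}$ and
\begin{equation*}
w(S)\leq1/t+\Delta^3/R\leq2\Delta^3/R\leq\theta/\Delta\enspace.
\end{equation*}
No nonzero vector of $V_T$ is supported in $S\setminus\{i\}$. Hence $\Lambda_T^S$ is generated by a single nonzero multiple $z'=A_Ty$ of $z$, where $y\in\Z^n$. We have $\lambda_iz'_i=\lambda^\top A_Ty\in\Z$ and $\lambda_i\notin\Z$, so $|z'_i|\geq2$. Thus $\mu(\Lambda_T^S)\geq2$, and by~\eqref{eq:mu} we can return $S$.

\emph{Case 2: $\cost(e_i)>\Delta^2/R$ for all $i\in I$.} Theorem~\ref{thm:key} gives a sign vector $\sigma$ with $\cost(\sigma)>\Delta^2$. Since $\ell(U)\leq1$, the box
\begin{equation*}
\{z\in\R^T\mid z_I=\sigma,\;z_{Z\setminus I}=0,\;\|z_U\|_\infty\leq\Delta^2\}
\end{equation*}
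is disjoint from $V_T$. By linear programming, we find $d\in V_T^\perp$ with $d^\top z>0$ on the whole box. This implies $\|d_Z\|_1-\Delta^2\|d_U\|_1>0$. The left-hand side is additive over conformal sums. By Lemma~\ref{lem:basic}, applied to $V_T^\perp$, we may therefore assume that $d$ is integral and $\|d\|_\infty\leq\Delta$.

Consider the two witnesses $\lambda\pm d/\Delta^2$. By~\eqref{eq:margin}, their entries on $Z$ lie in $[0,1]$. Averaged over the two signs, the term of $\Psi$ for $r\in Z$ therefore decreases by $d_r^2/\Delta^4\geq|d_r|/\Delta^4$. The term for $r\in U$ increases by at most $|d_r|/\Delta^2$. So one of the two witnesses decreases $\Psi$ by at least
\begin{equation*}
\big(\|d_Z\|_1-\Delta^2\|d_U\|_1\big)/\Delta^4\geq1/\Delta^4\enspace,
\end{equation*}
and we start the next iteration from it. This case occurs at most $m\Delta^4$ times.
\end{proof}

\section{Finding sign vectors of large extension cost}\label{sec:key}

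We now prove Theorem~\ref{thm:key}. Assuming that it fails, we find a large set $J\subseteq I$ on which the extension cost is comparable to the $\ell_\infty$-norm. The extensions of just $\log_2|J|$ vectors then suffice to distinguish all coordinates of $J$. Their joint support is light, but it must carry a subspace of large dimension, by the following bound. It restates the result that a rank-$k$ integer matrix with $k$ rows and maximal minors bounded by $\Delta$ has at most $\frac12(k^2+k)\Delta^2$ nonzero columns that are distinct up to sign.

\begin{theorem}[Lee, Paat, Stallknecht, and Xu~\cite{lpsx}]\label{thm:rows}
A $\Delta$-modular matrix with $k\geq1$ columns has at most $\Delta^2(k^2+k)+1\leq3\Delta^2k^2$ distinct rows.
\end{theorem}

Two rows are equal exactly if the two coordinates agree on the whole column space. So the bound holds for every basis matrix of a $k$-dimensional $\Delta$-modular subspace.

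The contradiction comes from the next lemma, which finds a cheap vector in any subspace of large dimension. Its proof is Dudley's sampling argument~\cite{dudley}, applied to fundamental vectors. Packing bounds of this type were used for fundamental circuits of matroids by Davies, Hatzel, Knauer, McCarty, and Ueckerdt~\cite{davies}.

\begin{lemma}\label{lem:sampling}
Let $V\subseteq\R^{J\cup U}$ be $\Delta$-modular, let $\ell\in\Q^U_{\geq0}$, and let $s\in\Z_{>0}$. If the projection of $V$ onto $J$ has dimension at least $k\coloneqq4\Delta^2s^2$, then there is $z\in V$ with
\begin{equation*}
\|z_J\|_\infty\geq1\qquad\text{and}\qquad\sum_{e\in U}\ell_e|z_e|\leq\frac{4\Delta\ln k}{s}\cdot\ell(U)\enspace.
\end{equation*}
\end{lemma}

\begin{proof}
Choose a coordinate basis $B$ containing a set $J'\subseteq J$ of size $k$, and consider its fundamental vectors $z^j$ for $j\in J'$. If $\ell(U)=0$, any of them will do. Otherwise, call a pair of them \emph{far} if the coordinates of $U$ on which they differ have total $\ell$-weight more than $\frac{2\ln k}{s}\ell(U)$. Sample $s$ elements of $U$ independently, with probabilities proportional to $\ell$. A far pair agrees on the sample with probability at most $e^{-2\ln k}=k^{-2}$. By a union bound, there is a nonempty set $X\subseteq U$ with $|X|\leq s$ on which no far pair agrees.

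Let $M$ be the matrix with columns $z^j_X$ for $j\in J'$. Projecting $\{z\in V\mid z_{B\setminus J'}=0\}$ onto $J'\cup X$ gives $\{(p,Mp)\mid p\in\R^{J'}\}$. Its orthogonal complement $\{(-M^\top y,y)\mid y\in\R^X\}$ is $\Delta$-modular and has dimension $|X|$. By Theorem~\ref{thm:rows}, $M$ has at most $3\Delta^2s^2<k$ distinct columns. Hence some pair $z^j,z^{j'}$ agrees on $X$ and is not far. The vector $z\coloneqq z^j-z^{j'}$ has $z_j=1$ and $\|z\|_\infty\leq2\Delta$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:key}]
For a sufficiently large absolute constant $\kappa_0$, the integers
\begin{equation*}
s\coloneqq\lceil\kappa_0(\Delta^2R)^{5/4}\rceil\qquad\text{and}\qquad h\coloneqq\lceil\log_2(48\Delta^6s^4)\rceil
\end{equation*}
satisfy $s>8\Delta^2Rh^2$. This is because $s\geq\Delta^2$, so that $h^2=O(s^{1/5})$. Since $8R\cdot2^h=O(\Delta^{16}R^6)$, we can choose $\kappa$ so that $|I|\geq8R\cdot2^h$.

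If $\cost(e_i)=\infty$ for some $i$, then one of the sign vectors $\mathbf1$ and $\mathbf1-2e_i$ has infinite cost, and we are done. So assume that $\cost$ is a seminorm. Let $\rho\coloneqq\min_i\cost(e_i)$, which we may assume to be positive. We construct polynomially many sign vectors and compute their costs by linear programming. It suffices to derive a contradiction from the assumption that all of them cost less than $R\rho$.

By linear programming duality, we can compute for each $i\in I$ a vector $y^i\in\Q^I$ with
\begin{equation*}
y^i_i=\cost(e_i)\geq\rho\qquad\text{and}\qquad|p^\top y^i|\leq\cost(p)\quad\forall p\in\R^I\enspace.
\end{equation*}
Our first sign vectors are the sign patterns of the $y^i$, with zeros treated as positive. Our assumption then gives $\|y^i\|_1<R\rho$.

Next, we pass to a subset on which the $y^i$ have almost disjoint supports, as in Rosenthal's lemma~\cite{rosenthal}. Distribute the elements of $I$ one by one into $4R$ classes. Put $i$ into a class minimizing the sum of $|y^i_j|+|y^j_i|$ over its current members $j$. In the end, the sum of $|y^i_j|$ over all ordered pairs $i\neq j$ in a common class is at most $\frac1{4R}\sum_i\|y^i\|_1<|I|\rho/4$. Hence at least half of the elements $i$ contribute at most $\rho/2$ to this sum. Some class contains a set $J$ of $2^h$ such elements. If $p$ is supported in $J$ and $i\in J$ maximizes $|p_i|$, then
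\begin{equation}\label{eq:linfty}
\cost(p)\geq|p^\top y^i|\geq|p_i|\Big(y^i_i-\sum_{j\in J\setminus\{i\}}|y^i_j|\Big)\geq\frac\rho2\|p\|_\infty\enspace.
\end{equation}

Label the elements of $J$ by distinct strings of $h$ bits. For $a\in[h]$, let $p^a\in\{0,1\}^I$ be the indicator vector of the elements of $J$ whose $a$-th bit is one. Our remaining sign vectors are $\mathbf1$ and the vectors $2p^a-\mathbf1$. By convexity, $\cost(p^a)<R\rho$. Extend each $p^a$ as in Lemma~\ref{lem:basic}\,\ref{it:support}, and let $U_0$ be the union of the supports of these extensions within $U$. Then $\ell(U_0)\leq h\Delta R\rho$.

Let $V_0$ consist of the vectors of $V$ supported in $J\cup U_0$. The projection of $V_0$ onto $J$ is $\Delta$-modular and contains all the vectors $p^a_J$. So a basis matrix of this projection has $2^h\geq48\Delta^6s^4$ distinct rows. By Theorem~\ref{thm:rows}, its dimension is at least $k\coloneqq4\Delta^2s^2$. Since $\ln k\leq h$, Lemma~\ref{lem:sampling} gives $z\in V_0$ with $\|z_J\|_\infty\geq1$ and
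\begin{equation*}
\cost(z_I)\leq\frac{4\Delta h}{s}\cdot h\Delta R\rho<\frac\rho2\enspace.
\end{equation*}
As $z_I$ is supported in $J$, this contradicts~\eqref{eq:linfty}.
\end{proof}

\section{Extension to~\eqref{eq:PACK} and~\eqref{eq:COVER}}\label{sec:packing}

Theorem~\ref{thm:general} does not directly give an approximation scheme here, because repairing a small fraction of the constraints may affect most of the variables. We therefore apply Theorem~\ref{thm:key} on the dual side, to linear combinations of rows, and charge each row for the variables it contains. This leads to the following rounding lemma.

\begin{lemma}\label{lem:round}
Consider a feasible instance of~\eqref{eq:PACK} with $u=\mathbf1$, and let $C\coloneqq c([n])$ and $1/\varepsilon\in\Z_{>0}$. In time polynomial in the input size, $\Delta$, and $1/\varepsilon$, one can find a feasible solution $x$ with
\begin{equation*}
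c^\top x\geq\LP-\varepsilon C-O(\Delta^{40}\varepsilon^{-12})\cdot c_{\max}\enspace.
\end{equation*}
\end{lemma}

We first deduce the two theorems from it.

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Let $x^0$ be an optimal vertex of the relaxation, and let $N_0$ be the set of its fractional coordinates. Each of them is at least $1/\Delta$, so $C\coloneqq c(N_0)\leq\Delta\cdot\LP$. Substitute $x=\lfloor x^0\rfloor+\xi$ in~\eqref{eq:PACK} and $x=\lceil x^0\rceil-\xi$ in~\eqref{eq:COVER}, where $\xi\in\{0,1\}^{N_0}$. In both cases we obtain a feasible packing instance in $\xi$, with the same additive loss against the relaxation.

If $C\leq\Delta^{40}c_{\max}$, we take $\xi=0$ and lose at most $C$. Otherwise $\Delta\leq n$, and we apply Lemma~\ref{lem:round} with $1/\varepsilon=\lceil(C/(\Delta^{40}c_{\max}))^{1/13}\rceil\leq n$. Either way, the running time is polynomial and the loss is $O(\Delta^{40/13}C^{12/13}c_{\max}^{1/13})$. Substituting $C\leq\Delta\cdot\LP$ gives the claim.
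\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ptas}]
We guess the most expensive part of a solution, as is usual for knapsack problems~\cite{frieze}. Let $\kappa'$ be the constant hidden in Theorem~\ref{thm:gap}, and let $K\coloneqq\lceil(\kappa'\Delta^4/\varepsilon)^{13}\rceil$. Enumerate all integer vectors $0\leq\bar x\leq u$ with $\|\bar x\|_1\leq K$. Each feasible $\bar x$ is a candidate solution. If $\|\bar x\|_1=K$, we also form the residual instance with right-hand side $b-A\bar x$ and upper bounds $u-\bar x$, keeping only the variables of cost at most $\min\{c_v\mid\bar x_v>0\}$. If it is feasible, we apply Theorem~\ref{thm:gap} and add $\bar x$ to obtain another candidate. We return the best candidate.

View an optimal solution, of value $\OPT$, as a multiset of variables. If it has at most $K$ members, it is a candidate. Otherwise, let $\bar x$ consist of its $K$ most expensive members. The residual instance then has $c_{\max}\leq\OPT/K$. If $\LP'$ is the value of its relaxation, the loss in Theorem~\ref{thm:gap} is at most $\varepsilon\max\{\LP',\OPT\}$. For~\eqref{eq:COVER}, we have $c^\top\bar x+\LP'\leq\OPT$, so the candidate costs at most $(1+\varepsilon)\OPT$. For~\eqref{eq:PACK}, we have $c^\top\bar x+\LP'\geq\max\{\LP',\OPT\}$, so the candidate has value at least $(1-\varepsilon)\OPT$.
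\end{proof}

\subsection{Proof of Lemma~\ref{lem:round}}

We may assume $c_{\max}>0$. Rounding the entries of $c$ down to multiples of $c_{\max}/n$ decreases $\LP$ by at most $c_{\max}$. After scaling and deleting the variables of cost zero, we may thus assume that $c$ consists of polynomially bounded positive integers. Define
\begin{equation*}
R\coloneqq\frac{8\Delta^4}{\varepsilon^2}\enspace,\qquad t\coloneqq t(\Delta,R)=O(\Delta^{40}\varepsilon^{-12})\enspace,\qquad\rho\coloneqq\frac{\varepsilon C}{2\Delta^2}\enspace.
\end{equation*}
On the polytope $P\coloneqq\{x\in[0,1]^n\mid Ax\leq b\}$, we use the convex potential
\begin{equation*}
\Phi(x)\coloneqq\sum_{v=1}^nc_v\big(x_v-\varepsilon x_v(1-x_v)\big)\enspace.
\end{equation*}
It equals $c^\top x$ at integer points and is at least $c^\top x-\varepsilon C/4$ everywhere. Setting a variable $v$ to zero keeps a point in $P$, because $A\geq0$, and decreases $\Phi$ by at most $c_v$.

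The algorithm maintains a set $N$ of free variables and a point $x\in P$ that is integral outside $N$. Let $P_N$ be the face of $P$ on which the variables outside $N$ are fixed to their current values. We start with $N=[n]$ and an optimal solution of the relaxation.

Each iteration first moves to a vertex of $P_N$ without decreasing $\Phi$, which is possible by convexity, and removes all integral variables from $N$. If $N=\emptyset$, we return $x$. Otherwise, let $\gamma\coloneqq\max_{v\in N}c_v$ and $I\coloneqq\{v\in N\mid c_v>\gamma/2\}$. Let $T$ be the set of rows with $a_r^\top x=b_r$, and let $M$ be the submatrix of $A$ with rows $T$ and columns $N$. We consider extension costs with $U\coloneqq T$ and
\begin{equation*}
V\coloneqq\{(p,\lambda)\in\R^I\times\R^T\mid M^\top\lambda=p\}\enspace,\qquad\ell_r\coloneqq\sum_{v\in N}M_{rv}c_v\enspace,
\end{equation*}
where vectors in $\R^I$ are padded with zeros on $N\setminus I$. The maximal minors of $M^\top$ stacked on an identity matrix are, up to sign, minors of $A$ or equal to one. So $V$ is $\Delta$-modular by Lemma~\ref{lem:basic}\,\ref{it:closed}. We apply the first of the following cases that holds.

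\emph{Case 1: $|I|<t$.} Set the variables of $I$ to zero and remove them from $N$. This decreases $\Phi$ by at most $t\gamma$ and at least halves $\gamma$. The total loss over all occurrences of this case is at most $2tc_{\max}$.

\emph{Case 2: $\cost(e_i)\leq\rho$ for some $i\in I$.} Lemma~\ref{lem:basic}\,\ref{it:support} gives $\lambda$ with $M^\top\lambda=e_i$ whose support $Z$ indexes independent rows of $M$ and satisfies $\ell(Z)\leq\Delta\rho$. Let $S$ be the set of free variables with a nonzero coefficient in some row of $Z$. Then $c(S)\leq\ell(Z)\leq\Delta\rho$. Set the variables of $S$ to zero and remove them from $N$.

We claim that this halves the largest absolute minor of $A$ on the free columns, where the empty minor counts as one. The vector $Mx_N$ is integral, whereas $\lambda^\top Mx_N=x_i$ is not. So $\lambda$ is not integral. As $M_Z^\top\lambda_Z$ is integral, any nonsingular $|Z|\times|Z|$ submatrix $H$ of $M_Z$ has $|\det H|\geq2$. The columns of $H$ lie in $S$, and the rows of $Z$ vanish on $N\setminus S$. Hence any nonsingular submatrix $H'$ of $A$ with columns in $N\setminus S$ forms a block triangular matrix together with $H$, of absolute determinant at least $2|\det H'|$. This proves the claim. So the case occurs at most $\log_2\Delta$ times, with a total loss of at most $\Delta^2\rho=\varepsilon C/2$.

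\emph{Case 3: $\cost(e_i)>\rho$ for all $i\in I$.} Theorem~\ref{thm:key} gives a sign vector $\sigma$ with
\begin{equation}\label{eq:expensive}
\cost(\sigma)>R\rho=4\Delta^2C/\varepsilon\enspace.
\end{equation}
Let $g\in\R^N$ be the gradient of $\Phi$ at $x$ in the free variables, so that $0\leq g_v\leq2\gamma$. Let $\beta\coloneqq\varepsilon\gamma/(2\Delta^2)$. We claim that $x$ does not maximize both of the linear objectives $g+\beta\sigma$ and $g-\beta\sigma$ over $P_N$.

Suppose it does. No bound on a free variable is tight at $x$, so there are $\lambda^+,\lambda^-\in\R^T_{\geq0}$ with $M^\top\lambda^\pm=g\pm\beta\sigma$. Then $(\lambda^+-\lambda^-)/(2\beta)$ extends $\sigma$, and we obtain
\begin{equation*}
\cost(\sigma)\leq\frac1{2\beta}\sum_{r\in T}\ell_r(\lambda_r^++\lambda_r^-)=\frac1\beta\sum_{v\in N}c_vg_v\leq\frac{2\gamma C}{\beta}=\frac{4\Delta^2C}{\varepsilon}\enspace,
\end{equation*}
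contradicting~\eqref{eq:expensive}.

By solving two linear programs, we therefore find a vertex $x'$ of $P_N$ such that $d\coloneqq x'_N-x_N$ satisfies $g^\top d>-\beta\|d_I\|_1$. Each of the vertices $x$ and $x'$ has a common denominator of at most $\Delta$. So $d_v^2\geq|d_v|/\Delta^2$ for all $v$, and
\begin{equation*}
\Phi(x')-\Phi(x)=g^\top d+\varepsilon\sum_{v\in N}c_vd_v^2>-\beta\|d_I\|_1+\frac{\varepsilon\gamma}{2\Delta^2}\|d_I\|_1=0\enspace.
\end{equation*}
As $c$ and $1/\varepsilon$ are integral, this gain is at least $\varepsilon/\Delta^4$. We replace $x$ by $x'$.

\medskip

It remains to add up. The first two cases shrink $N$, so they occur at most $n$ times, and together they decrease $\Phi$ by at most $C$. Since $0\leq\Phi\leq C$, Case~3 occurs at most $2C\Delta^4/\varepsilon$ times. Thus the algorithm stops within the claimed time, and the integer point it returns satisfies
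\begin{equation*}
c^\top x=\Phi(x)\geq\LP-\varepsilon C/4-\varepsilon C/2-2tc_{\max}\enspace.
\end{equation*}
This proves Lemma~\ref{lem:round}.\qed

\section{Barriers for stronger guarantees}\label{sec:barriers}

A modest strengthening of Theorem~\ref{thm:general} would already settle the conjecture. Suppose that, for unit weights and some fixed $a>0$, one could achieve $\varepsilon=m^{-a}$ in polynomial time. Given an instance with $m$ rows, repeat every row equally often, until there are more than $m^{1/a}$ rows. This preserves $\Delta$-modularity. A violated constraint now accounts for a $1/m$-fraction of all rows, which is more than allowed. So the returned point would be feasible and optimal.

In Theorem~\ref{thm:gap}, the exponent of $\LP$ cannot be smaller than $1/2$, even for $\Delta=2$. For every $h$, there is a graph $G$ with $O(h^2)$ edges and degrees bounded by an absolute constant that has no two vertex-disjoint odd cycles, but in which at least $h$ vertices are needed to meet all odd cycles. The Escher walls are such graphs (see~\cite{reed}). The largest absolute minor of the incidence matrix of a graph is $2^k$, where $k$ is the maximum number of vertex-disjoint odd cycles~\cite{grossman}. So the stable set problem on $G$ is a totally $2$-modular packing program. Let $c_v$ be the degree of $v$. The relaxation then has value $|E(G)|$, and the value of a stable set is the number of edges it meets. These edges form a bipartite graph, so at least $h$ edges are missed. Hence the integrality gap is at least $h=\Omega(\sqrt{\LP})$, while $c_{\max}=O(1)$.

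\section{Conclusions}

We showed that a bound on the subdeterminants suffices to solve arbitrary integer programs up to an $\varepsilon$-fraction of their constraints, and packing and covering programs up to relative error $\varepsilon$. The proofs use the bound only through Cramer's rule, determinants of block triangular matrices, and the number of distinct rows.

We have not resolved the exact conjecture, and the proof of Theorem~\ref{thm:general} shows where our approach stops. In the absence of small obstructions, we find directions that lead to an integer point and disturb only a light set of rows. However, we cannot ensure that these rows move to their feasible side.

Two more questions remain. One is whether the exponent $12/13$ in Theorem~\ref{thm:gap} can be lowered to $1/2$, up to logarithmic factors. The other is whether our schemes can be made to run in time $f(\Delta,\varepsilon)$ times a fixed polynomial in the input size.

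\end{document}
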